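\documentclass[10pt]{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{url,hyperref}

\newtheorem{definition}{Definition}
\newtheorem{notation}[definition]{Notation}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{question}{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ev}{ev}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\def\oM{\overline{\mathcal{M}}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\GV}{\mathsf{GV}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\R}{\mathsf{R}}

\title{Counting curves through general points of Fano threefolds}
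\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano threefold with very ample anticanonical bundle, and write $(-K_X)^3=2\gamma-2$. We count the curves of geometric genus $g$ and anticanonical degree $2n$ through $n$ general points of $X$. For $g\le\gamma-2$, we prove that the answer in every curve class is the Gopakumar--Vafa invariant. For $g=\gamma-1$, nodal canonical curves produce a discrepancy, which we compute. In particular, the number of degree $d$ space curves through $2d$ general points is determined for all $d$ and all $g\le32$. It equals the Gopakumar--Vafa invariant of $\bP^3$ up to genus $31$, and is strictly smaller in genus $32$ for all $d\ge19$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties in this paper are complex.

\subsection{Curves through general points}\label{sec:question}

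Let $X$ be a smooth, projective threefold and let $\beta\in H_2(X,\bZ)$. Curves of class $\beta$ are expected to move in a family of dimension $-K_X\cdot\beta$, whatever their genus, and passing through a point is a condition of codimension $2$. We therefore assume that
\begin{equation}\label{eq:dimension}
-K_X\cdot\beta=2n,\qquad n\ge1.
\end{equation}

\begin{question}\label{q:count}
Let $x_1,\ldots,x_n\in X$ be general points. How many integral curves $Z\subset X$ of class $\beta$ and geometric genus $g$ contain $x_1,\ldots,x_n$?
\end{question}

We denote the answer, which may be infinite, by $\N_{g,\beta}$. Its virtual counterpart is the Gromov--Witten invariant
$$
\GW_{g,\beta}=\int_{[\oM_{g,n}(X,\beta)]^{\mathrm{vir}}}\ev^*[x],
$$
where $\ev:\oM_{g,n}(X,\beta)\to X^n$ is the evaluation map and $x=(x_1,\ldots,x_n)$. This invariant is a sum of contributions from the connected components of $\ev^{-1}(x)$. It differs from $\N_{g,\beta}$ already in genus $1$, because one may attach contracted components to a curve of smaller genus. The effect of doing so was computed by Pandharipande.

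\begin{theorem*}\cite[\S2.3]{P99}
Let $Z\subset X$ be a smooth, connected curve of class $\beta$ and genus $h\le g$ through $x_1,\ldots,x_n$. Suppose that $Z$ is an infinitesimally isolated solution, that is, $H^0(Z,N_{Z/X}(-x_1-\cdots-x_n))=0$. Then the stable maps with image $Z$ form an open and closed substack of $\ev^{-1}(x)$, whose contribution $c_{h,g}$ to $\GW_{g,\beta}$ is given by
\begin{equation}\label{eq:local}
\sum_{g\ge h}c_{h,g}\,u^{2g-2h}=\left(\frac{\sin(u/2)}{u/2}\right)^{2h-2+2n}.
\end{equation}
\end{theorem*}

Following \cite{P99,P02}, the \textbf{Gopakumar--Vafa invariants} $\GV_{g,\beta}$ are defined by the triangular system
\begin{equation}\label{eq:GV}
\GW_{g,\beta}=\sum_{h=0}^g c_{h,g}\,\GV_{h,\beta}.
\end{equation}
Zinger \cite{Zinger} proved that they are integers, and that they count pseudo-holomorphic curves with signs for a generic almost complex structure; see also \cite{DW}. The complex structure of $X$ is far from generic, so this leaves open whether they count algebraic curves.

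\begin{question}\label{q:enumerative}
Up to which genus does the equality $\N_{g,\beta}=\GV_{g,\beta}$ hold?
\end{question}

\subsection{Curves in $\bP^3$}

For $X=\bP^3$, Question \ref{q:count} asks for the number $\N_{g,d}$ of space curves of degree $d$ and genus $g$ through $2d$ general points. The existence of such curves is the interpolation problem, studied through the normal bundle by Perrin \cite{Perrin}. For Brill--Noether curves it was solved by Vogt, and later in all projective spaces by Larson--Vogt \cite{LV}; see \cite{CLV} for a survey.

\begin{theorem*}\cite{Vogt}
Suppose that $4d\ge3g+12$ and $(d,g)\ne(5,2),(6,4)$. Then there is a smooth, connected curve of degree $d$ and genus $g$ through $2d$ general points of $\bP^3$.
\end{theorem*}

Much less is known about their number. Plane curves have been counted in every genus \cite{CH}. In $\bP^3$, rational curves are counted by quantum cohomology \cite{FP} and elliptic curves by the work of Getzler \cite{Getzler} and Vakil \cite{Vakil}; for genus at most $2$, see also \cite{P99}. We know of no earlier count valid in all degrees for any genus $g\ge3$. On the other hand, all of the invariants $\GV_{g,d}$ can be computed by virtual localization \cite{GP}.

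Starting in genus $3$, space curves can move in families of larger than the expected dimension: plane quartics depend on $17$ parameters rather than $16$. Such a curve may occur as a component of a stable map of arbitrarily large degree, so the difficulty does not disappear when $d\gg g$.

\subsection{Fano threefolds}

We will work in the following generality.

\begin{notation}\label{not:fano}
From now on, $X$ is a smooth Fano threefold with $-K_X$ very ample. Its \textbf{genus} $\gamma\ge3$ is defined by $(-K_X)^3=2\gamma-2$. We regard $X$ as a subvariety of $\bP^{\gamma+1}$ via $|-K_X|$, so that $\cO_X(1)=\omega_X^{-1}$. In \S\ref{sec:deformations}--\ref{sec:critical}, the degree of a curve means its degree in this embedding. We write $\kappa\in H_2(X,\bZ)$ for the class of a linear section of $X$ of codimension $2$.
\end{notation}

A smooth hyperplane section of $X$ is a K3 surface. A one-dimensional linear section $Z$ of codimension $2$ has degree $2\gamma-2$ and arithmetic genus $\gamma$, and $\cO_Z(1)\cong\omega_Z$ by adjunction. For $\bP^3$, we have $\gamma=33$, and these sections are the complete intersections of two quartics. The quadric and cubic threefolds have $\gamma=28$ and $\gamma=13$, respectively.

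\subsection{Results and overview of the paper}

In \S\ref{sec:deformations}, we show that a curve through $m$ general points behaves as expected if its genus is less than $m$. In \S\ref{sec:span}, we show that a curve of genus at least $m$ and degree at most $2m$ can only pass through $m$ general points if $m\ge\gamma-1$. These two facts are applied in \S\ref{sec:enumerative} to the components of a stable map, and give:

\begin{theorem}\label{thm:enumerative}
Let $\beta$ satisfy \eqref{eq:dimension}. Assume that either
\begin{enumerate}[label=(\alph*)]
\item $g\le\gamma-2$, or
\item $n\le\gamma-1$ and $\beta\ne\kappa$.
\end{enumerate}
Then $\N_{g,\beta}$ is finite, and
$$
\N_{g,\beta}=\GV_{g,\beta}.
$$
All of the curves counted are smooth, except possibly for linear sections of $X$ when $(g,\beta)=(\gamma-2,\kappa)$.
\end{theorem}

In particular, the Gopakumar--Vafa invariants are non-negative in this range.

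In the next genus, reducible curves contribute to $\GV_{g,\beta}$. We classify them and compute their multiplicities in \S\ref{sec:critical}, with the following result:

\begin{theorem}\label{thm:critical}
Let $\beta\ne\kappa$ satisfy \eqref{eq:dimension}. Then $\N_{\gamma-1,\beta}$ is finite, and
$$
\N_{\gamma-1,\beta}=\GV_{\gamma-1,\beta}-12(\gamma+3)(n-\gamma+1)\binom{n}{\gamma-1}\GV_{0,\beta-\kappa},
$$
where the last term is read as zero if $n\le\gamma-1$. In the remaining class, we have $\N_{\gamma-1,\kappa}=\infty$.
\end{theorem}

Thus, the answer to Question \ref{q:enumerative} is exactly $\gamma-2$. In \S\ref{sec:P3}, we specialize to space curves.

\begin{corollary}\label{cor:P3}
Let $X=\bP^3$.
\begin{enumerate}[label=(\roman*)]
\item If $g\le31$ or $d\le15$, then $\N_{g,d}=\GV_{g,d}$.
\item We have $\N_{32,16}=\infty$, and for $d\ge17$,
$$
\N_{32,d}=\GV_{32,d}-864(d-16)\binom{2d}{32}\GV_{0,d-16}.
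$$
The second term is non-zero unless $d=18$.
\item For every $g\ge32$ and all sufficiently large $d$, there is a stable map of genus $g$ and degree $d$ through $2d$ general points whose image is reducible.
\end{enumerate}
\end{corollary}

We do not determine $\N_{g,\beta}$ when both $g\ge\gamma$ and $n\ge\gamma$. In that range, Question \ref{q:count} remains open.

\begin{remark}
Very ampleness cannot be weakened to ampleness. If $X$ is the product of $\bP^1$ and a del Pezzo surface of degree $2$, then $\gamma=7$, but a general point lies on a pencil of genus $1$ curves of anticanonical degree $2$.
\end{remark}

\section{Deformations of curves through general points}\label{sec:deformations}

In this section, we study curves of geometric genus $h$ through $m>h$ general points. The idea is that an obstruction to deforming such a curve would produce $m$ independent differentials on its normalization. For $h=0$, this is the familiar freeness of rational curves through a general point \cite[II.3]{Kollar}. For maps with a fixed domain, the analogous bound appears in the work of Lian--Pandharipande \cite{LP}.

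Let $M_{h,e}$ be the quasi-projective scheme parametrizing maps $f:C\to X$ of degree $e$ that are birational onto their image, where $C$ is a smooth, connected curve of genus $h$. The \textbf{normal sheaf} of $f$ is
$$
N_f=\coker(df:T_C\to f^*T_X).
$$
It has rank $2$, it has torsion exactly at the zeroes of $df$, and $\chi(N_f)=e$ by Riemann--Roch. The tangent space to $M_{h,e}$ at $f$ is $H^0(C,N_f)$. If $H^1(C,N_f)=0$, then $M_{h,e}$ is smooth of dimension $e$ at $f$; see \cite[\S3.4]{Sernesi}.

Let $B$ be an irreducible component of $M_{h,e}$ with its reduced structure. Let $\cC\to B$ be the universal curve, and let $\cC^m_B$ be its $m$-fold fiber product over $B$. We call $B$ \textbf{$m$-dominant} if the evaluation map $\cC^m_B\to X^m$ is dominant. Since $M_{h,e}$ has finitely many components, any of its maps whose image contains $m$ general points lies in an $m$-dominant component.

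\begin{lemma}\label{lem:vanishing}
Let $B$ be $m$-dominant, and let $f:C\to X$ be a general point of $B$.
\begin{enumerate}[label=(\roman*)]
\item For general $p_1,\ldots,p_m\in C$, the map $H^0(C,N_f)\to\bigoplus_{i=1}^m N_f|_{p_i}$ is surjective.
\item If $A$ is any divisor on $C$ with $h^0(C,\omega_C(A))<m$, then $H^1(C,N_f(-A))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By generic smoothness, the differential of $\cC_B^m\to X^m$ is surjective at a general point $(f,p_1,\ldots,p_m)$. Its composition with the projection to $\bigoplus N_f|_{p_i}$ factors through $T_fB\subset H^0(C,N_f)$. This proves (i).

Suppose that $H^1(C,N_f(-A))\ne0$. By Serre duality, there is a non-zero homomorphism $\varphi:N_f\to\omega_C(A)$. Having fixed $A$ and $\varphi$, choose distinct points $p_1,\ldots,p_m$ as in (i) at which $\varphi$ is surjective. Then
$$
H^0(C,\omega_C(A))\to\bigoplus_{i=1}^m\omega_C(A)|_{p_i}
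$$
is surjective, so $h^0(C,\omega_C(A))\ge m$. This proves (ii).
\end{proof}

\begin{definition}\label{def:regular}
A \textbf{regular curve} through $m\ge1$ general points of $X$ is an integral curve of degree $2m$ and geometric genus less than $m$ containing these points.
\end{definition}

\begin{proposition}\label{prop:regular}
Fix a closed subset $Y\subset X$ of dimension at most $1$, and a divisor $W\subset X$, possibly empty, that is smooth outside $Y$. Let $x_1,\ldots,x_m\in X$ be general points.

An integral curve of geometric genus less than $m$ through $x_1,\ldots,x_m$ has degree at least $2m$, and there are only finitely many regular curves through these points. Let $Z$ be one of them, of geometric genus $h$, and let $f:C\to X$ be its normalization. Then:
\begin{enumerate}
\item $f$ is an immersion, the $x_i$ are smooth points of $Z$, and $H^0(C,N_f(-D))=0$, where $D$ is the sum of their preimages;
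\item $Z$ is disjoint from $Y$, and $f$ is transverse to $W$;
\item if $h\le m-2$, then $Z$ is smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
We need only consider the finitely many pairs $(h,e)$ with $h<m$ and $e\le2m$. Let $B\subset M_{h,e}$ be $m$-dominant, and let $f\in B$ be general. Lemma \ref{lem:vanishing}(ii) with $A=0$ gives $H^1(C,N_f)=0$. Hence $B$ has dimension $e$ and $T_fB=H^0(C,N_f)$. Lemma \ref{lem:vanishing}(i) now gives $e\ge2m$, so $e=2m$.

It follows that $\dim\cC^m_B=3m$, and that $\cC_B^m\to X^m$ is generically finite. Its general fiber is therefore finite, and is contained in any dense open subset of $\cC_B^m$ fixed in advance. So it suffices to check (1)--(3) at a general point $(f,p_1,\ldots,p_m)$ of $\cC_B^m$.

The points $p_i$ are general on $C$, so they map to smooth points of $Z$. The surjection of Lemma \ref{lem:vanishing}(i) is an isomorphism for dimension reasons. Its kernel is $H^0(C,N_f(-D))$, and contains all torsion sections of $N_f$. Thus $N_f$ is torsion-free, and we obtain (1).

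For every $a\in C$, we have $h^0(C,\omega_C(a))=h<m$. By Lemma \ref{lem:vanishing}(ii), the bundle $N_f$ is globally generated. After shrinking $B$, the evaluation map $\cC\to X$ is therefore smooth. The preimage of $Y$ has codimension at least $2$ in $\cC$, so it does not dominate $B$, and after shrinking again it is empty. The preimage of $W$ is then a smooth divisor in $\cC$. By generic smoothness, its general fiber over $B$ is reduced. This gives (2).

Finally, suppose that $h\le m-2$. For distinct $a,b\in C$, we have $h^0(C,\omega_C(a+b))=h+1<m$, so $H^0(C,N_f)$ surjects onto $N_f|_a\oplus N_f|_b$. After shrinking $B$, the map $\cC^2_B\to X^2$ is smooth away from the diagonal of $\cC_B^2$. The pairs of distinct points with equal image thus have codimension $3$ in $\cC^2_B$, and do not dominate $B$. Hence $f$ is an injective immersion, which is (3).
\end{proof}

We will apply the Proposition with $Y$ and $W$ depending on other general points. This is legitimate: a constructible subset of $X^{m'}\times X^m$ whose fiber over a general point of $X^{m'}$ is not dense is itself not dense. Taking $Y$ to be the union of the regular curves through the first $m'$ points, we find:

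\begin{corollary}\label{cor:disjoint}
Regular curves through disjoint subsets of a general set of points of $X$ are disjoint.
\end{corollary}

\section{Curves of large genus}\label{sec:span}

We now turn to the curves not covered by Proposition \ref{prop:regular}. A curve of large genus and small degree has a small linear span, and we compare this span with that of the points.

\begin{lemma}\label{lem:general_position}
Let $1\le m\le\gamma-1$, and let $\Pi\subset\bP^{\gamma+1}$ be the span of $m$ general points of $X$. Then $\dim\Pi=m-1$, and the scheme $X\cap\Pi$ is finite and reduced. If $m\le\gamma-2$, it consists of the $m$ given points. If $m=\gamma-1$, then $\Pi$ is a general linear space of codimension $3$, and $X\cap\Pi$ consists of $2\gamma-2$ points.
\end{lemma}

\begin{proof}
A general linear space of dimension $\gamma-2$ meets $X$ transversally in $2\gamma-2$ points. By the General Position Theorem \cite[\S III.1]{ACGH}, applied to a general curve section of $X$, any $\gamma-1$ of these points are linearly independent. In particular, the rational map sending $\gamma-1$ points of $X$ to their span dominates the Grassmannian. This settles the case $m=\gamma-1$.

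If $m\le\gamma-2$, complete the given points to $\gamma-1$ general points, with span $\Pi'$. Then $X\cap\Pi$ is a subscheme of the reduced scheme $X\cap\Pi'$. It contains no further point, because any $m+1$ points of $X\cap\Pi'$ are independent.
\end{proof}

\begin{proposition}\label{prop:span}
Let $Z\subset X$ be an integral curve through $m\ge1$ general points, with
$$
\deg Z\le2m\qquad\text{and}\qquad p_a(Z)\ge m.
$$
Then $m\ge\gamma-1$. If $m=\gamma-1$, then $Z=X\cap\Lambda$ for a linear space $\Lambda$ of codimension $2$.
\end{proposition}

\begin{proof}
Write $L=\cO_Z(1)$. We first claim that $h^0(L)\le m+1$, with equality only if $\deg Z=2m$. If $h^1(L)=0$, this follows from $h^0(L)=\deg Z+1-p_a(Z)$. If $h^1(L)>0$, we repeat the usual proof of Clifford's inequality. The dualizing sheaf $\omega_Z$ is torsion-free, so the multiplication
$$
H^0(L)\times H^0(\omega_Z\otimes L^{-1})\to H^0(\omega_Z)
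$$
has no zero divisors. Hopf's lemma on bilinear maps gives $h^0(L)+h^1(L)\le p_a(Z)+1$. Adding the Riemann--Roch formula, we get $2h^0(L)\le\deg Z+2$, and the claim follows.

Now suppose that $m\le\gamma-1$. Let $\Pi$ be the span of the points, and let $\Lambda$ be the span of $Z$. By Lemma \ref{lem:general_position}, the space $\Pi$ has dimension $m-1$ and does not contain $Z$. By the claim, $\dim\Lambda=m$ and $\deg Z=2m$. Thus $\Pi$ is a hyperplane in $\Lambda$, and $Z\cap\Pi$ is a subscheme of $X\cap\Pi$ of length $2m$. By Lemma \ref{lem:general_position} again, this forces $m=\gamma-1$.

In this case, $\Lambda$ has codimension $2$, and $X\cap\Lambda$ has dimension $1$ because its hyperplane section $X\cap\Pi$ is finite. It is therefore a Cohen--Macaulay curve of degree $2\gamma-2=\deg Z$ containing $Z$, so it is equal to $Z$.
\end{proof}

\section{The enumerative range}\label{sec:enumerative}

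Fix $\beta$ satisfying \eqref{eq:dimension} and general points $x_1,\ldots,x_n$. For $S\subset\{1,\ldots,n\}$, write $x_S=\{x_i:i\in S\}$.

\begin{notation}\label{not:cycle}
Given a genus $g$ stable map $\mu:\Sigma\to X$ in $\ev^{-1}(x)$, write
$$
\mu_*[\Sigma]=\sum_j a_jZ_j,
$$
where the $Z_j$ are distinct integral curves and $a_j\ge1$. Let $e_j$ and $h_j$ be the degree and the geometric genus of $Z_j$. Let $S_j=\{i:x_i\in Z_j\}$ and $m_j=|S_j|$. We call $Z_j$ \textbf{superabundant} if $e_j\le2m_j$ and $h_j\ge m_j$.
\end{notation}

The $Z_j$ are dominated by distinct components of $\Sigma$, so
\begin{equation}\label{eq:genus_sum}
\sum_jh_j\le g.
\end{equation}
By Proposition \ref{prop:span}, a superabundant component satisfies
\begin{equation}\label{eq:superabundant}
h_j\ge m_j\ge\gamma-1.
\end{equation}
A component that is not superabundant satisfies $e_j\ge2m_j$. Indeed, either $e_j>2m_j$, or $h_j<m_j$ and Proposition \ref{prop:regular} applies.

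\begin{lemma}\label{lem:decomposition}
Suppose that $e_j\ge2m_j$ for all $j$. Then $a_j=1$ and $e_j=2m_j$ for all $j$, and the sets $S_j$ partition $\{1,\ldots,n\}$. Each component $Z_j$ that is not superabundant is a regular curve through $x_{S_j}$, and these components are pairwise disjoint.
\end{lemma}

\begin{proof}
Each $x_i$ lies on some $Z_j$, so
$$
2n=\sum_ja_je_j\ge\sum_je_j\ge2\sum_jm_j\ge2n.
$$
Equality holds throughout, which gives the first assertion because $e_j>0$. The second follows from the definitions and Corollary \ref{cor:disjoint}.
\end{proof}

The next statement also covers genus $\gamma-1$, for use in \S\ref{sec:critical}.

\begin{proposition}\label{prop:main_contribution}
Assume that $(g,\beta)$ satisfies (a) or (b) of Theorem \ref{thm:enumerative}, or that $g=\gamma-1$ and $\beta\ne\kappa$. Then $\N_{h,\beta}$ is finite for $h\le g$. The stable maps with no superabundant component form an open and closed substack of $\ev^{-1}(x)$, whose contribution to $\GW_{g,\beta}$ is
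$$
\sum_{h=0}^gc_{h,g}\,\N_{h,\beta}.
$$
\end{proposition}

\begin{proof}
The image of a stable map is connected. By Lemma \ref{lem:decomposition}, a stable map with no superabundant component therefore has as its cycle a single regular curve through all $n$ points.

Conversely, let $Z$ be an integral curve of class $\beta$ and geometric genus $h\le g$ through all $n$ points. We claim that $Z$ is regular. If not, then $h\ge n$, and Proposition \ref{prop:span} gives $g\ge h\ge n\ge\gamma-1$. This is impossible in case (a). In the other two cases, it forces $n=\gamma-1$. Then $Z$ is a linear section, contradicting $\beta\ne\kappa$. In particular, $\N_{h,\beta}$ is finite.

It remains to show that the maps with image $Z$ are open and closed and contribute $c_{h,g}$. If $Z$ is smooth, this follows from Proposition \ref{prop:regular}(1) and Pandharipande's theorem in \S\ref{sec:question}.

Suppose that $Z$ is singular. By Proposition \ref{prop:regular}(3), we have $h=n-1$, and so $p_a(Z)\ge n$. Proposition \ref{prop:span} then shows that
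\begin{equation}\label{eq:singular}
h=n-1\ge\gamma-2,\quad\text{with equality only if $Z$ is a linear section and $\beta=\kappa$.}
\end{equation}
This excludes case (b), and forces $h=g$ in the other two cases. The domain of a genus $g$ stable map with cycle $Z$ then consists of the normalization $C$ of $Z$ and contracted rational trees, each attached to $C$ at one point. Such a tree carries at most one marked point, since the $x_i$ are distinct, so stability rules it out. By Proposition \ref{prop:regular}(1), the marked points on $C$ are uniquely determined, and the tangent space $H^0(C,N_f(-D))$ to $\ev^{-1}(x)$ vanishes. We obtain one reduced, isolated point without automorphisms, which contributes $1=c_{g,g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:enumerative}]
We claim that no stable map in $\ev^{-1}(x)$ has a superabundant component. In case (a), this follows from \eqref{eq:genus_sum} and \eqref{eq:superabundant}. In case (b), such a component would have $m_j=n=\gamma-1$. By Proposition \ref{prop:span}, it would be a linear section, of degree $2n$. It would then be the whole cycle, and we would have $\beta=\kappa$.

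Proposition \ref{prop:main_contribution} now gives $\GW_{g,\beta}=\sum_{h\le g}c_{h,g}\N_{h,\beta}$. Hypotheses (a) and (b) are preserved when $g$ decreases, so comparison with \eqref{eq:GV} and induction on $g$ yield $\N_{g,\beta}=\GV_{g,\beta}$. The assertion about smoothness follows from \eqref{eq:singular}.
\end{proof}

\section{Genus \texorpdfstring{$\gamma-1$}{gamma-1}}\label{sec:critical}

We begin with an outline. The linear sections of class $\kappa$ form a family of dimension $2\gamma$, which is $2$ more than expected. Through $\gamma-1$ general points there is consequently a one-parameter family of nodal sections, of geometric genus $\gamma-1$. These sweep out a surface, which meets every rational curve through the remaining points. We will show that the resulting reducible curves are the only new solutions, and that each has multiplicity one.

\subsection{Nodal linear sections}\label{sec:net}

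Let $\Pi$ be the span of $\gamma-1$ general points of $X$, and let
$$
\pi:X\setminus\Pi\to\bP^2
$$
be the projection from $\Pi$. For $t\in\bP^2$, let $\Lambda_t\supset\Pi$ be the corresponding linear space of codimension $2$, and put $X_t=X\cap\Lambda_t$. By Lemma \ref{lem:general_position}, every $X_t$ is a curve that is smooth along $X\cap\Pi$. Let $\Delta\subset\bP^2$ be the closed set of those $t$ for which $X_t$ is singular.

\begin{lemma}\label{lem:discriminant}
The set $\Delta$ is the union of a finite set and a reduced curve $\Delta_1$ of degree $6\gamma+18$. For all but finitely many $t\in\Delta$:
\begin{enumerate}[label=(\roman*)]
\item $t$ is a smooth point of $\Delta_1$;
\item $X_t$ is integral, and its only singularity is one node;
\item the image of $d\pi$ at this node is $T_t\Delta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A general line $\ell\subset\bP^2$ corresponds to a general hyperplane $H\supset\Pi$. Since $\Pi$ is general, $X\cap H$ is a smooth K3 surface, and $\{X_t\}_{t\in\ell}$ is a general pencil of its hyperplane sections. This is a Lefschetz pencil \cite[Chapter 2]{Voisin}: each singular member has one node and no other singularity. The pencil has $2\gamma-2$ base points, and its smooth members have genus $\gamma$. Computing the Euler characteristic of its total space, we find
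$$
24+(2\gamma-2)=2(2-2\gamma)+\#(\Delta\cap\ell).
$$
Hence $\#(\Delta\cap\ell)=6\gamma+18$, which proves the first assertion.

If a member of the pencil were reducible, it would consist of two smooth curves meeting at one point $q$. On either component $A$, the bundle $\cO(1)\cong\omega_{X_t}$ would restrict to $\omega_A(q)$, which is not globally generated. So all members are integral. A general line meets each component of $\Delta_1$ in general points, and (i) and (ii) follow.

At a node, the tangent space to $X_t$ has dimension $2$, so $d\pi$ has rank $1$. As $t$ varies, the nodes trace out a curve in $X$ that is generically \'etale over $\Delta_1$. The image of $d\pi$ at a general node therefore contains $T_t\Delta_1$, which gives (iii).
\end{proof}

Let $W\subset X$ be the divisor cut out by the cone over $\Delta_1$ with vertex $\Pi$, so that
\begin{equation}\label{eq:W}
W\in|\cO_X(6\gamma+18)|.
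\end{equation}
Let $Y\subset X$ be the union of $X\cap\Pi$, of the curves $X_t$ for the finitely many $t\in\Delta$ excluded in Lemma \ref{lem:discriminant}, and of the closure of the set of nodes of the remaining singular $X_t$. Then $\dim Y\le1$. The divisor $W$ is smooth outside $Y$, because there $\pi$ is a submersion and maps $W$ to the smooth locus of $\Delta_1$.

When the $\gamma-1$ points are $x_S$, we denote these two subsets by $W_S$ and $Y_S$.

\subsection{Characterization of the reducible solutions}

For the rest of this section, let $g=\gamma-1$ and $n\ge\gamma$. Consider the triples $(S,Z_1,z)$ where:
\begin{itemize}
\item $S\subset\{1,\ldots,n\}$ has $\gamma-1$ elements;
\item $Z_1$ is a rational curve of class $\beta-\kappa$ through the points $x_i$ with $i\notin S$;
\item $z\in Z_1\cap W_S$.
\end{itemize}
The curve $Z_1$ is regular, and it is smooth by Theorem \ref{thm:enumerative}, since $0\le\gamma-3$. By Proposition \ref{prop:regular}(2), it avoids $Y_S$ and is transverse to $W_S$. Its degree is $2(n-\gamma+1)$. By \eqref{eq:W} and Theorem \ref{thm:enumerative}, the number of triples is
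\begin{equation}\label{eq:R}
\R_\beta=\binom{n}{\gamma-1}\cdot\GV_{0,\beta-\kappa}\cdot2(n-\gamma+1)(6\gamma+18).
\end{equation}

Given a triple, let $Z_0=X_{\pi(z)}$ be the linear section through $x_S$ and $z$. Since $z\notin Y_S$, the curve $Z_0$ satisfies (i)--(iii) of Lemma \ref{lem:discriminant} and is smooth at $z$. Moreover, $z$ is none of the $x_i$, because $x_i\in Y_S$ for $i\in S$ and $x_i\notin W_S$ for $i\notin S$. Gluing the normalization of $Z_0$ to $Z_1$ at $z$, and marking the preimages of the $x_i$, we obtain a stable map $\mu_{(S,Z_1,z)}\in\ev^{-1}(x)$ of genus $\gamma-1$. Distinct triples give distinct stable maps.

\begin{proposition}\label{prop:classification}
The stable maps in $\ev^{-1}(x)$ with a superabundant component are exactly the maps $\mu_{(S,Z_1,z)}$.
\end{proposition}

\begin{proof}
The component $Z_0$ of $\mu_{(S,Z_1,z)}$ is superabundant. Conversely, let $\mu:\Sigma\to X$ have components $Z_0,\ldots,Z_k$ as in Notation \ref{not:cycle}, with $Z_0$ superabundant. We determine first the cycle and then the domain.

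\begin{enumerate}[label=\underline{Step \arabic*},leftmargin=*]
\item By \eqref{eq:genus_sum} and \eqref{eq:superabundant}, we have $h_0=m_0=\gamma-1$ and $h_j=0$ for $j\ge1$. Put $S=S_0$. By Proposition \ref{prop:span}, the curve $Z_0$ is a linear section through $x_S$, so $e_0=2m_0$. It is singular, since its arithmetic genus is $\gamma$.

The other components are not superabundant, so Lemma \ref{lem:decomposition} applies. The cycle is reduced, the $S_j$ form a partition, and $Z_1,\ldots,Z_k$ are pairwise disjoint regular rational curves. We have $k\ge1$ because $n\ge\gamma$. By connectedness, each of $Z_1,\ldots,Z_k$ meets $Z_0$.

There are finitely many regular curves through $x_{S_1}$. Each avoids $Y_S$ and meets $W_S$ in a finite set, so each meets only finitely many singular linear sections through $x_S$. The union of all sections met in this way is a curve that depends only on $x_S$ and $x_{S_1}$, and it contains $Z_0$. If $k\ge2$, then $Z_2$ avoids this curve by Proposition \ref{prop:regular}(2), a contradiction. Hence $k=1$, and $Z_1$ has class $\beta-\kappa$.

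\item The curve $\Sigma$ has exactly two non-contracted components $C_0$ and $C_1$, which map birationally to $Z_0$ and $Z_1$. The geometric genus of $C_0$ is $g$. So all components of $\Sigma$ are smooth, all except $C_0$ are rational, and the dual graph is a tree.

A maximal connected contracted subcurve meets each of $C_0$ and $C_1$ at most once, and carries at most one marked point. By stability, it must meet both and carry a marked point. This is impossible, since no $x_i$ lies on both $Z_0$ and $Z_1$. Therefore $\Sigma=C_0\cup C_1$, with one node, whose image is a point $z\in Z_0\cap Z_1$. Since $Z_1$ avoids $Y_S$, we have $z\in W_S$, and $\mu=\mu_{(S,Z_1,z)}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Multiplicities of the reducible solutions}

\begin{proposition}\label{prop:multiplicity}
Each $\mu_{(S,Z_1,z)}$ is a reduced, isolated point of $\ev^{-1}(x)$ without automorphisms.
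\end{proposition}

\begin{proof}
Write $\mu:\Sigma=C_0\cup C_1\to X$ for the stable map, and $q$ for the node of $\Sigma$. Let $f_j=\mu|_{C_j}$, and let $D_j$ be the divisor of marked points on $C_j$. Both $f_j$ are immersions. The map $\mu$ is birational onto its image, so it has no automorphisms. We must show that a first-order deformation $\mu_\varepsilon$ fixing the images of the marked points is trivial.

Put $t=\pi(z)$, and let $a,b\in C_0$ be the preimages of the node of $Z_0=X_t$. Since $\cO_{Z_0}(1)\cong\omega_{Z_0}$, we have
\begin{equation}\label{eq:canonical}
f_0^*\cO(1)\cong\omega_{C_0}(a+b).
\end{equation}
Choose linear forms $F,G$ defining $\Lambda_t$, where $F$ corresponds to the tangent line to $\Delta_1$ at $t$. Their differentials give a homomorphism
$$
(dF,dG):N_{f_0}\to f_0^*\cO(1)^{\oplus2}.
$$
It is an isomorphism away from $a$ and $b$, and hence is injective. We will use two properties of $F$. First, $dF$ vanishes at the node of $Z_0$, by Lemma \ref{lem:discriminant}(iii). Second, the kernel of $dF$ at $z$ is $T_zW_S$, so $dF$ is non-zero on $T_zZ_1$.

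\begin{enumerate}[label=\underline{Step \arabic*},leftmargin=*]
\item We show that $\mu_\varepsilon$ does not smooth the node $q$. Near $q$, its domain has equation $uv=c\varepsilon$ for some $c\in\bC$, where $u$ is a coordinate on $C_0$ and $v$ is a coordinate on $C_1$.

The form $F$ vanishes on $Z_0$. Over $C_0\setminus\{q\}$, we therefore have $\mu_\varepsilon^*F=\varepsilon\sigma$ for a section $\sigma$ of $f_0^*\cO(1)$. Locally, $\sigma$ is obtained by applying $dF$ to a section of $f_0^*T_X$, so it vanishes at $a$ and $b$. By \eqref{eq:canonical}, we may regard $\sigma$ as a regular differential on $C_0\setminus\{q\}$.

In a trivialization near $q$, we can write $\mu_\varepsilon^*F=vA(u,v)+\varepsilon A'(u,v)$. Here $A(0,0)\ne0$, because $dF$ is non-zero on $T_zZ_1$. Substituting $v=c\varepsilon/u$, we get
$$
\sigma=\frac{cA(u,0)}{u}+A'(u,0).
$$
By the residue theorem, a differential on $C_0$ cannot have a single simple pole. Thus $c=0$.

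\item The deformation now restricts to deformations of $f_0$ and $f_1$, which determine sections $\xi_j\in H^0(C_j,N_{f_j}(-D_j))$. The image of $q$ moves by a vector $w\in T_zX$, whose class modulo $T_zZ_j$ is $\xi_j(q)$. By Proposition \ref{prop:regular}(1), we have $\xi_1=0$, so $w\in T_zZ_1$.

By \eqref{eq:canonical}, the space $H^0(C_0,f_0^*\cO(1))$ has dimension $\gamma$. As $Z_0$ spans $\Lambda_t\cong\bP^{\gamma-1}$, this space consists of the linear forms on $\Lambda_t$. The points $x_S$ span the hyperplane $\Pi\subset\Lambda_t$. So $H^0(C_0,f_0^*\cO(1)(-D_0))$ is spanned by an equation $\lambda$ of $\Pi$, and both $dF(\xi_0)$ and $dG(\xi_0)$ are multiples of $\lambda$. Note that $\lambda$ vanishes neither at $a$ nor at $q$, since neither the node of $Z_0$ nor $z$ lies on $\Pi$.

Now $dF(\xi_0)$ vanishes at $a$, so it is zero. Evaluating at $q$ gives $dF(w)=0$, and hence $w=0$. Then $dG(\xi_0)$ vanishes at $q$, so it is zero as well. We conclude that $\xi_0=0$.
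\end{enumerate}

The deformations of both immersions $f_j$ are thus trivial. The images of the marked points and of $q$ do not move, so neither do these points themselves. Hence $\mu_\varepsilon$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Lemma \ref{lem:discriminant} provides infinitely many integral curves of class $\kappa$ and geometric genus $\gamma-1$ through $\gamma-1$ general points. So $\N_{\gamma-1,\kappa}=\infty$.

Let $\beta\ne\kappa$. If $n\le\gamma-1$, the claim is part of Theorem \ref{thm:enumerative}. If $n\ge\gamma$, then Propositions \ref{prop:main_contribution}, \ref{prop:classification} and \ref{prop:multiplicity} give
$$
\GW_{\gamma-1,\beta}=\sum_{h=0}^{\gamma-1}c_{h,\gamma-1}\,\N_{h,\beta}+\R_\beta.
$$
By Theorem \ref{thm:enumerative}, we have $\N_{h,\beta}=\GV_{h,\beta}$ for $h\le\gamma-2$. Comparing with \eqref{eq:GV}, we find $\GV_{\gamma-1,\beta}=\N_{\gamma-1,\beta}+\R_\beta$, and \eqref{eq:R} completes the proof.
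\end{proof}

\section{Space curves}\label{sec:P3}

We return to $X=\bP^3$, with $d$ denoting the usual degree. Here $(-K_X)^3=64$, so $\gamma=33$. The class $\kappa$ has degree $16$, and $n=2d$.

\begin{proof}[Proof of Corollary \ref{cor:P3}]
Part (i) is Theorem \ref{thm:enumerative}, and the formula in (ii) is Theorem \ref{thm:critical}. There is one line through two points, and there is no conic through four general points. By Vogt's theorem, $\N_{0,d'}>0$ for all $d'\ge3$. Hence $\GV_{0,d-16}=\N_{0,d-16}$ vanishes only for $d=18$.

For (iii), let $S$ consist of $32$ of the indices. When $d$ is large, Vogt's theorem gives a smooth curve $Z_1$ of degree $d-16$ and genus $g-32$ through the remaining $2d-32$ points, and this curve is regular. By Proposition \ref{prop:regular}(2), it meets the ample divisor $W_S$ at a point $z\notin Y_S$. Gluing $Z_1$ at $z$ to the normalization of the nodal linear section through $x_S$ and $z$ gives the required stable map.
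\end{proof}

The invariants $\GV_{g,d}$ of small degree and genus are tabulated in \cite{NZ}. By Corollary \ref{cor:P3} and Theorem \ref{thm:enumerative}, the following are the numbers of smooth curves of degree $d$ and genus $g$ through $2d$ general points of $\bP^3$.
$$
\begin{array}{c|rrrr}
 & d=4 & d=5 & d=6 & d=7\\
\hline
g=0 & 4 & 105 & 2576 & 122129\\
g=1 & 1 & 42 & 2860 & 225734\\
g=2 & 0 & 0 & 312 & 83790\\
g=3 & 0 & 0 & 11 & 10800
\end{array}
$$
Two entries can be confirmed directly. Eight general points lie on a single pencil of quadrics, so $\N_{1,4}=1$. A quintic of genus $2$ lies on a quadric, while ten general points do not, so $\N_{2,5}=0$. The latter is the first exception in Vogt's theorem.

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Volume I}, Springer, 1985.

\bibitem{CH} L. Caporaso and J. Harris, \emph{Counting plane curves of any genus}, Invent. Math. \textbf{131} (1998), 345--392.

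\bibitem{CLV} I. Coskun, E. Larson and I. Vogt, \emph{Stability of natural bundles on curves}, arXiv:2602.03944.

\bibitem{DW} A. Doan and T. Walpuski, \emph{Counting embedded curves in symplectic $6$-manifolds}, Comment. Math. Helv. \textbf{98} (2023).

\bibitem{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 45--96.

\bibitem{Getzler} E. Getzler, \emph{Intersection theory on $\oM_{1,4}$ and elliptic Gromov--Witten invariants}, J. Amer. Math. Soc. \textbf{10} (1997), 973--998.

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999), 487--518.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LV} E. Larson and I. Vogt, \emph{Interpolation for Brill--Noether curves}, Forum Math. Pi \textbf{11} (2023), e25.

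\bibitem{LP} C. Lian and R. Pandharipande, \emph{Enumerativity of virtual Tevelev degrees}, arXiv:2110.05520.

\bibitem{NZ} J. Niu and A. Zinger, \emph{Lower bounds for enumerative counts of positive-genus real curves}, Adv. Math. \textbf{339} (2018), 191--247.

\bibitem{P99} R. Pandharipande, \emph{Hodge integrals and degenerate contributions}, Comm. Math. Phys. \textbf{208} (1999), 489--506.

\bibitem{P02} R. Pandharipande, \emph{Three questions in Gromov--Witten theory}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. II, 503--512.

\bibitem{Perrin} D. Perrin, \emph{Courbes passant par $m$ points g\'en\'eraux de $\bP^3$}, M\'em. Soc. Math. France \textbf{28--29} (1987).

\bibitem{Sernesi} E. Sernesi, \emph{Deformations of algebraic schemes}, Springer, 2006.

\bibitem{Vakil} R. Vakil, \emph{The enumerative geometry of rational and elliptic curves in projective space}, J. Reine Angew. Math. \textbf{529} (2000), 101--153.

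\bibitem{Vogt} I. Vogt, \emph{Interpolation for Brill--Noether space curves}, Manuscripta Math. \textbf{156} (2018), 137--147.

\bibitem{Voisin} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem{Zinger} A. Zinger, \emph{A comparison theorem for Gromov--Witten invariants in the symplectic category}, Adv. Math. \textbf{228} (2011), 535--574.

\end{thebibliography}
\end{document}
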